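\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm, amssymb}
\usepackage{geometry}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[pro]{Notation}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\bm}{\mathbf m}
\newcommand{\bn}{\mathbf n}
\newcommand{\kmn}{K^\ell_{\bm,\bn}}

\title[Small knots converging to hyperbolic space]{Hyperbolic space is a Benjamini--Schramm limit of small knot complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{57K10, 57K32}

\begin{abstract}
Given $R,\epsilon>0$ we find a hyperbolic knot in $S^3$ whose complement contains no closed essential surface and has injectivity radius greater than $R$ on all but an $\epsilon$ fraction of its volume. Thus $\HH$ is a Benjamini--Schramm limit of knot complements in $S^3$, and also of non-Haken integer homology spheres.
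\end{abstract}
\maketitle

\section{Introduction}
\label{sec:introduction}

All manifolds below are orientable and all hyperbolic metrics are complete (further terminology is collected in Section~\ref{sec:prelims}). For a hyperbolic 3-manifold $M$, let $M_{\le R}$ be the set of points at which the injectivity radius is at most $R$. Following~\cite{seven}, a sequence $M^i$ of hyperbolic 3-manifolds of finite volume {\it Benjamini--Schramm converges to $\HH$} if for every $R>0$
\[\lim_{i\to\infty}\frac{\vol(M^i_{\le R})}{\vol(M^i)}=0.\]
Such sequences are easily made from finite covers. It is harder to decide whether they can be topologically simple. For instance, every hyperbolic knot complement in $S^3$ has a closed geodesic of length less than $7.36$~\cite{AR}, and Cooper asked whether every closed hyperbolic manifold of sufficiently large injectivity radius is Haken~\cite[Problem~3.58]{kirby}. The results closest to ours are these:
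\begin{description}
\item[Rational homology spheres] They can have arbitrarily large injectivity radius, by Calegari--Dunfield~\cite{CD} and Boston--Ellenberg~\cite{BE}.
\item[Integer homology spheres] They can Benjamini--Schramm converge to $\HH$, by Brock--Dunfield~\cite{BD}.
\item[Knots] Their complements in $S^3$ can contain arbitrarily large embedded balls, by Purcell--Souto~\cite{PS}. Leininger and Wu~\cite{LW} find knots in any closed manifold for which all short geodesics of the complement are null-homotopic in the ambient manifold; in $S^3$ this imposes no condition.
\item[Small manifolds] Non-Haken manifolds and exteriors of small knots in $S^3$ can have arbitrarily large Heegaard genus, by Agol~\cite{agol} and Worden~\cite{worden}.
\end{description}

These results leave two questions. Can knot complements in $S^3$ Benjamini--Schramm converge to $\HH$? Can non-Haken manifolds? The first asks for the analogue for knots of the theorem of~\cite{BD}, and the second is the averaged form of Cooper's question. One construction answers both:

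\begin{thm}
\label{thm:main}
Given $R>0$ and $\epsilon>0$, there is a small hyperbolic knot $K\subset S^3$ with
\[\vol\big((S^3\setminus K)_{\le R}\big)<\epsilon\,\vol(S^3\setminus K).\]
\end{thm}

\begin{cor}
\label{cor:main}
There is a sequence of small hyperbolic knots in $S^3$ whose complements Benjamini--Schramm converge to $\HH$. There is also a sequence of non-Haken hyperbolic integer homology spheres that does so.
\end{cor}

In particular, non-Haken hyperbolic manifolds contain arbitrarily large embedded balls, which to our knowledge is also new. Large balls force large Heegaard genus~\cite{BCW}, so the unboundedness results of Agol and Worden follow as well. Our manifolds have very short geodesics, and we do not settle Cooper's question in its original form.

The method is that of Baker, Kobayashi and Rieck~\cite{BKR}, which builds on~\cite{baker,BGL}. They apply a product of large Dehn twists to a curve on a fiber of the trefoil. The twists are realized by surgery on the boundaries of nested annuli, so the knots lie in $S^3$ and their exteriors are fillings of one hyperbolic link exterior. Smallness holds when the exponents avoid finitely many equations. We do the same on a Heegaard surface of large genus and obtain:

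\begin{thm}
\label{thm:knots}
Given $R>0$, there are a constant $C$ and hyperbolic knots $K^\ell\subset S^3$, one for each large integer $\ell$, with these three properties:
\begin{enumerate}
\item $K^\ell$ is small.
\item $\vol\big((S^3\setminus K^\ell)_{\le R}\big)\le C$.
\item $\lim_{\ell\to\infty}\vol(S^3\setminus K^\ell)=\infty$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:main} follows by taking $\ell$ large, and the first half of Corollary~\ref{cor:main} by taking $R=i$ and $\epsilon=1/i$. For the second half, let $K$ be as in Theorem~\ref{thm:main} and let $M$ be the homology sphere obtained by $1/q$ surgery on $K$, with $q$ large. By Lemma~\ref{lem:filling}, $M$ is hyperbolic and $\vol(M_{\le R})<\epsilon\vol(M)$. By Lemma~\ref{lem:generic}, an essential surface in $M$ could be isotoped into the exterior of $K$. There it would be boundary parallel, and so it would compress in $M$. Hence $M$ is non-Haken, and only Theorem~\ref{thm:knots} remains to be proved.

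Two further ideas are borrowed. Twisting generically along a sequence of pants decompositions of a planar surface, in order to apply Hatcher's theorem on boundary slopes, is due to Agol~\cite{agol} and was adapted to knots by Worden~\cite{worden}. Placing a high power of a pseudo-Anosov map between drilled multicurves, and then filling along long slopes, is due to Brock and Dunfield~\cite{BD}. The proofs of smallness in~\cite{BKR,agol,worden} rest on a classification of the closed surfaces in the whole manifold, and we have no such classification in a region of large injectivity radius. Instead, Lemma~\ref{lem:barrier} uses actions on trees to rule out closed surfaces regardless of what that region contains.

The proof is divided as follows:
\begin{enumerate}
\item[\S\ref{sec:prelims}] We fix terminology and record what we need about trees and Dehn filling.
\item[\S\ref{sec:construction}] We define knots $\kmn$, depending on an integer $\ell$ and two integer vectors. Their exteriors are fillings of a hyperbolic link exterior $X_\ell$ (Lemma~\ref{lem:link}).
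\item[\S\ref{sec:small}] We show that $\bm$ and $\bn$ can be chosen large with $\kmn$ small (Proposition~\ref{pro:small}).
\item[\S\ref{sec:radius}] We show that the volume of $X_\ell$ tends to infinity while that of its thin part stays bounded (Proposition~\ref{pro:radius}).
\item[\S\ref{sec:hyperbolicity}] We transfer the geometry of $X_\ell$ to the knots (Proposition~\ref{pro:hyperbolicity}) and deduce Theorem~\ref{thm:knots}.
\end{enumerate}

\section{Preliminaries}
\label{sec:prelims}

We write $N(\cdot)$ for an open regular neighborhood and $E(\cdot)$ for the exterior of a knot or link. Surfaces in 3-manifolds are connected and properly embedded. A closed surface is {\it essential} if it is incompressible, is not boundary parallel, and is not a sphere bounding a ball. A compact 3-manifold without closed essential surfaces is {\it small}, and so is a knot whose exterior is small. A closed irreducible manifold is {\it non-Haken} if it is small. Geometric statements about a compact manifold bounded by tori refer to its interior.

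Groups act on simplicial trees without inversions. An element or subgroup is {\it elliptic} if it fixes a vertex. When $\pi_1(M)$ acts on a tree, a curve or connected submanifold of $M$ is {\it elliptic} if the image of its fundamental group is. The following is in~\cite[I.6.5]{serre}.

\begin{lem}
\label{lem:serre}
Let a group act on a tree.
\begin{enumerate}
\item If $a$, $b$ and $ab$ are elliptic, then $a$ and $b$ fix a common vertex.
\item If each pair in a finite family of subgroups fixes a common vertex, then the whole family does.
\end{enumerate}
\end{lem}

\begin{lem}
\label{lem:trees}
Let $M$ be a compact irreducible 3-manifold.
\begin{enumerate}
\item If $F\subset M$ is a closed essential surface, then $\pi_1(M)$ acts on a tree, fixing no vertex, so that each component of $M\setminus F$ is elliptic.
\item If $M$ is small and $\pi_1(M)$ acts on a tree so that each component of $\partial M$ is elliptic, then $\pi_1(M)$ fixes a vertex.
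\end{enumerate}
\end{lem}

\begin{proof}
For (1) take the Bass--Serre tree of the splitting along $F$. If a vertex were fixed, then $F$ would separate and $\pi_1(F)$ would surject onto the group of one side. That side would be a product~\cite[Theorem~10.2]{hempel}, making $F$ boundary parallel. For (2), an action that fixes no vertex yields an essential surface disjoint from the elliptic boundary components~\cite[Proposition~2.3.1]{CS}.
\end{proof}

We use Hatcher's theorem on boundary slopes in this form:

\begin{thm}[\cite{hatcher}]
\label{thm:hatcher}
Let $X$ be a compact irreducible 3-manifold whose boundary consists of $r$ tori. There are finitely many linear subspaces of $H_1(\partial X;\mathbb R)$, each of dimension at most $r$, with the following property. The boundary of any incompressible, boundary incompressible surface in $X$ can be oriented, coherently on each torus, so that its class lies in one of these subspaces.
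\end{thm}

\begin{lem}
\label{lem:generic}
Let $X$ be a compact irreducible 3-manifold with incompressible boundary. Choose $d$ torus components of $\partial X$, with homology bases $\mu_i,\lambda_i$. For $\bn\in\mathbb Z^d$ let $X(\bn)$ be the filling along the slopes $\mu_i+n_i\lambda_i$. There is a nonzero polynomial $f$ such that if $f(\bn)\neq0$, then $X(\bn)$ is irreducible and each of its closed essential surfaces can be isotoped into the interior of $X$.
\end{lem}

\begin{proof}
Suppose that the conclusion fails for $\bn$. If $X(\bn)$ is reducible, choose a reducing sphere that meets the filling solid tori in as few meridian disks as possible. Otherwise, isotope the offending surface to minimize the number of such disks. Let $G$ be the part of the sphere or surface that lies in $X$. It has nonempty boundary, and by minimality it is incompressible. It is not a boundary parallel annulus, since the sphere would then be isotopic into a solid torus.

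Let $J\subset\{1,\dots,d\}$ index the tori that $G$ meets. Form $X_J$ from $X$ by gluing a twisted $I$-bundle to each boundary component not indexed by $J$. The gluing surfaces are incompressible on both sides. Therefore $X_J$ is irreducible, and in $X_J$ the surface $G$ is still incompressible and not a boundary parallel annulus. As $\partial X_J$ consists of tori, $G$ is also boundary incompressible. So one of the subspaces $U$ that Theorem~\ref{thm:hatcher} provides for $X_J$ contains a vector $\sum_{i\in J}w_i(\mu_i+n_i\lambda_i)$ with all $w_i\ne0$.

Write vectors of $U$ as $\sum (p_i\mu_i+q_i\lambda_i)$. The $|J|$ ratios $q_i/p_i$ are rational functions on the projective space of $U$, whose dimension is less than $|J|$. Hence they satisfy a nonzero polynomial relation, and so do the integers $n_i$, $i\in J$. Let $f$ be the product of these polynomials over the finitely many pairs $(J,U)$ that occur.
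\end{proof}

\begin{lem}
\label{lem:filling}
Let $X$ be hyperbolic of finite volume. Let $M^i$ be obtained by filling a fixed set of its cusps along slopes whose lengths all tend to infinity. Then $M^i$ is hyperbolic for large $i$, $\vol(M^i)\to\vol(X)$, and $\limsup\vol(M^i_{\le R})\le\vol(X_{\le R})$.
\end{lem}

\begin{proof}
By Thurston's Dehn surgery theorem, the $M^i$ are eventually hyperbolic and converge geometrically to $X$, and their volumes converge; see~\cite{notes} and~\cite[Chapter~E]{BP}. A compact subset of the open set $X\setminus X_{\le R}$ therefore embeds in $M^i\setminus M^i_{\le R}$ for large $i$, with bilipschitz constant tending to $1$. Thus $\liminf\vol(M^i\setminus M^i_{\le R})\ge\vol(X\setminus X_{\le R})$. Subtracting from the total volumes gives the last claim.
\end{proof}

\section{The knots}
\label{sec:construction}

The link built in this section plays the part of the link $\mathcal L_7$ in~\cite{BKR}.

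\begin{notation}
\label{not:curves}
Fix $R>0$. Choose a pseudo-Anosov map $\phi$ of a closed connected surface of genus $g\ge4$ whose mapping torus has injectivity radius greater than $R$ everywhere. To get one, start with any hyperbolic surface bundle with fiber of genus $4$ and use residual finiteness to pass to a finite cover.

Let $\Gamma$ be the 1-skeleton of the prism over a $(g-1)$-gon, drawn on a 2-sphere in $S^3$. It is trivalent, with $2g-2$ vertices and $3g-3$ edges. Let $W$ be a closed regular neighborhood of $\Gamma$ and let $V$ be the closure of its complement. These are handlebodies of genus $g$. We regard $\phi$ as a map of $\Sigma=\partial V=\partial W$. We also fix a homeomorphism $h\colon V\to W$ and a nonseparating simple closed curve $c\subset\Sigma$.

Choose an embedded path in $\Gamma$ through all the vertices. Let $x\subset\Sigma$ consist of the meridians of the $g$ edges not on the path, and let $S=\Sigma\setminus N(x)$. Then $S$ is a sphere with $2g$ holes, and the meridians of the edges on the path cut it into a linear chain of pairs of pants. Put $k=2g-1$. View $S$ as a disk with $k$ holes in a row, and for $1\le i\le j\le k$ let $c_{ij}$ be the round curve that encloses holes $i,\dots,j$. We make this identification so that the meridians of the edges on the path are $c_{12},c_{13},\dots,c_{1,k-1}$. The curves $c_{ii}$ and $c_{1k}$ are parallel to components of $x$. Define multicurves
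\[A_2=x\cup c_{12},\qquad A_j=\bigcup_{1\le i<j}c_{ij}\quad(2<j<k),\qquad A_k=\bigcup_{2\le i<k}c_{ik}.\]
For $2\le j\le k$, the multicurve $A_j$ is contained in the pants decomposition
\[P_j=x\cup A_j\cup\bigcup_{j<l<k}c_{1l}\]
of $\Sigma$. Note that $P_2$ consists of the meridians of all the edges of $\Gamma$.
\end{notation}

Three properties of these curves will be used.

\begin{lem}
\label{lem:curves}
With the notation above:
\begin{enumerate}
\item Every simple closed curve in $S$ bounds a disk in $W$.
\item The map $\pi_1(S)\to\pi_1(V)$ is onto.
\item $V\setminus P_2$ has a hyperbolic metric of finite volume with totally geodesic boundary, in which the curves of $P_2$ give the cusps.
\end{enumerate}
\end{lem}

\begin{proof}
Cutting $W$ along the disks bounded by $x$ leaves a ball whose boundary contains $S$. This gives (1). In the complementary ball, the $g$ remaining edges of $\Gamma$ lie on a properly embedded disk, so they form a trivial tangle. Its exterior is $V$ and its punctured boundary sphere is $S$. This gives (2).

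The dual of $\Gamma$ is a simplicial triangulation of the sphere. By the Koebe--Andreev--Thurston theorem it is the nerve of a circle packing~\cite[Chapter~13]{notes}. Add the circle through the three corners of each interstice. The planes spanned by all these circles bound a right-angled ideal polyhedron. It has an ideal vertex for each edge of $\Gamma$, a face for each face of $\Gamma$, and a triangular face for each vertex of $\Gamma$. The sphere containing $\Gamma$ cuts $V\setminus P_2$ into two copies of this polyhedron. Doubling along the faces that come from faces of $\Gamma$ gives (3).
\end{proof}

We recall how surgery realizes Dehn twists. Suppose that multicurves $\xi_1,\dots,\xi_r$ lie at increasing heights in $\Sigma\times[a,b]$. Frame each component by its level surface, and perform $1/n$ surgery on it for some integer $n$ depending on the component. Let $T_i$ be the product of the corresponding powers of the Dehn twists along the components of $\xi_i$; we call $T_i$ a {\it multitwist} along $\xi_i$. With a suitable sign convention, the surgered manifold has a homeomorphism to $\Sigma\times[a,b]$ that is the identity below $\xi_1$ and equals $T_1\cdots T_i$ on a level just above $\xi_i$. In particular:
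\begin{equation}
\label{eq:pushoff}
\text{the longitudes of $\xi_j$ are homotopic to $T_1\cdots T_{j-1}(\xi_j)\times\{a\}$.}
\end{equation}

\begin{notation}
\label{not:link}
Insert a collar, so that $S^3=V\cup(\Sigma\times[-2k,k])\cup W$ with $V$ at the bottom. From now on $\ell$ is so large that $\phi^\ell(c)$ has nonzero geometric intersection number with every curve of $h(P_k)$. Let
\[\mathcal A=\bigcup_{j=2}^kA_j\times\{j-2k\},\quad
\mathcal B_\pm=\bigcup_{j=2}^kh(A_j)\times\{\pm(k+1-j)\},\quad
K_0=\phi^\ell(c)\times\{0\},\]
and let $X_\ell=E(\mathcal A\cup\mathcal B_-\cup K_0\cup\mathcal B_+)$. Let $d$ be the number of components of $\mathcal A$, and number the components of $\mathcal A$, $\mathcal B_-$ and $\mathcal B_+$ correspondingly. Given $\bm,\bn\in\mathbb Z^d$, perform surgery on the $i$th components of $\mathcal A$, $\mathcal B_-$ and $\mathcal B_+$ with coefficients $1/m_i$, $1/n_i$ and $-1/n_i$. We write $\kmn$ for the image of $K_0$.
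\end{notation}

Corresponding components of $\mathcal B_-$ and $\mathcal B_+$ cobound vertical annuli, and the surgeries on them are nested annular twists as in~\cite{BGL,BKR}.

\begin{lem}
\label{lem:sphere}
The surgered manifold is $S^3$.
\end{lem}

\begin{proof}
Let $\alpha$ and $\beta$ be the products of multitwists produced by $\mathcal A$ and $\mathcal B_-$. Then $\mathcal B_+$ produces $\beta^{-1}$, so the surgered manifold is obtained by gluing $W$ to $V$ by $\alpha\beta\beta^{-1}=\alpha$. By Lemma~\ref{lem:curves}(1), $\alpha$ extends over $W$.
\end{proof}

The proof shows that $\kmn$ is the curve $\alpha\beta\phi^\ell(c)$ on the Heegaard surface $\Sigma\subset S^3$.

For the geometry of $X_\ell$ we use the following case of Thurston's hyperbolization theorem for acylindrical pared manifolds~\cite{morgan}. Let $Y$ be a punctured or closed hyperbolic surface other than a thrice-punctured sphere. Let $\xi,\xi'\subset Y$ be multicurves such that every essential nonperipheral simple closed curve has nonzero geometric intersection number with $\xi$ or $\xi'$. Then
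\begin{equation}
\label{eq:block}
(Y\times[0,1])\setminus(\xi\times\{0\}\cup\xi'\times\{1\})
\end{equation}
has a hyperbolic metric of finite volume with totally geodesic boundary. Let $Q_\ell$ be this manifold for $Y=\Sigma$, $\xi=h(P_k)$ and $\xi'=\phi^\ell(c)$.

\begin{lem}
\label{lem:link}
$X_\ell$ is hyperbolic of finite volume. It contains two isometric copies of $Q_\ell$ with disjoint embedded interiors, corresponding to $\Sigma\times[-1,0]$ and $\Sigma\times[0,1]$. In particular $\Sigma\times\{-1/2\}$ is incompressible in $X_\ell$.
\end{lem}

\begin{proof}
Place the multicurves
\[P_2,\dots,P_k,\quad h(P_2),\dots,h(P_k),\quad \phi^\ell(c),\quad h(P_k),\dots,h(P_2)\]
at the consecutive integer heights $2-2k,\dots,k-1$. Whenever a curve occurs at two consecutive heights, join the two copies by a vertical annulus. The curves of $x$ occur in all the $P_j$, the curve $c_{1l}$ occurs in $P_2,\dots,P_l$, and each remaining curve of $A_j$ occurs only in $P_j$. The multicurves $P_k$ and $h(P_2)$ share no curve: by Lemma~\ref{lem:curves}, the curves of the first are trivial in $\pi_1(W)$ and those of the second are not. So we have merely stretched some components of the link into annuli, and the complement is unchanged.

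Cut this complement along the levels at these heights. The two end pieces are copies of $V\setminus P_2$, and Lemma~\ref{lem:curves}(3) applies to them. Between two consecutive multicurves there is one piece for each component $Y$ of the complement of their common curves. If $Y$ is a thrice-punctured sphere, the piece is a product and we collapse it to $Y$. Otherwise it has the form~\eqref{eq:block}. The hypothesis on intersections holds because an essential curve disjoint from a pants decomposition belongs to it.

At height $0$ the two copies of $Q_\ell$ are glued by the identity. All other gluings are along thrice-punctured spheres, where every homeomorphism is isotopic to an isometry. We thus obtain a hyperbolic metric of finite volume. In every cusp of every piece, take the horospherical annulus whose core has one fixed small length. These annuli fit together into tori, so the metric is complete. Finally, $Q_\ell$ has totally geodesic boundary, so it is $\pi_1$-injective in $X_\ell$.
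\end{proof}

\section{Smallness}
\label{sec:small}

Throughout this section $\ell$ is fixed. Lemma~\ref{lem:generic} will let us assume that the twisting curves are elliptic. The multicurves $A_j$ were chosen so that this makes all of $S$ elliptic, whatever the exponents are.

\begin{lem}
\label{lem:barrier}
Let $\pi_1(\Sigma)$ act on a tree, and for $2\le j\le k$ let $T_j$ be a multitwist along $A_j$. Suppose that for each $j$ all curves of $T_2\cdots T_{j-1}(A_j)$ are elliptic. Then $S$ is elliptic.
\end{lem}

\begin{proof}
For $j<k$ let $Y_j\subset S$ be the subsurface enclosed by $c_{1j}$, and let $Y_k=S$. Take the standard generators $y_1,\dots,y_k$ of $\pi_1(S)$. Then $c_{ij}$ represents $y_i\cdots y_j$, and $\pi_1(Y_j)$ is conjugate to $\langle y_1,\dots,y_j\rangle$. We may assume that $T_j$ preserves $S$ and is the identity on $S\setminus Y_j$.

We show by induction that each $Y_j$ is elliptic. The hypothesis for $j=2$ makes the curves of $x$ elliptic, so the annulus $Y_1$ is elliptic. Let $j\ge2$, assume that $Y_{j-1}$ is elliptic, and put $\psi=T_2\cdots T_{j-1}$. For $1\le i\le j$ the curve $\psi(c_{ij})$ is elliptic, since it belongs to $\psi(A_j)$ or is parallel to a curve of $x$. The map $\psi$ preserves both $Y_{j-1}$ and $Y_j$. So for this step we may precompose the action with $\psi_*$, and assume that $Y_{j-1}$ and the curves $c_{1j},\dots,c_{jj}$ themselves are elliptic.

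For $1\le i<j$ let $a_i=y_i\cdots y_{j-1}$. These elements generate $\langle y_1,\dots,y_{j-1}\rangle$ and fix a common vertex. The elements $y_j$ and $a_iy_j$ are elliptic, since they represent $c_{jj}$ and $c_{ij}$. By Lemma~\ref{lem:serre}(1), $a_i$ and $y_j$ fix a common vertex. By Lemma~\ref{lem:serre}(2), the group $\langle a_1,\dots,a_{j-1},y_j\rangle=\langle y_1,\dots,y_j\rangle$ is elliptic.
\end{proof}

The coefficients on $\mathcal B_-$ and $\mathcal B_+$ are tied together, so Lemma~\ref{lem:generic} cannot be applied to all the surgery curves at once. We apply it first to $\mathcal B_+$ and then to $\mathcal A$. Let $X^+$ be the part of $X_\ell$ that lies above $\Sigma\times\{-1/2\}$. Let $Z_\bn$ be obtained from $X^+$ by filling along $\mathcal B_+$ as in Notation~\ref{not:link}. Its boundary consists of $\Sigma\times\{-1/2\}$ and $\partial N(K_0)$.

\begin{lem}
\label{lem:inner}
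There is a nonzero polynomial $f$ such that $Z_\bn$ is irreducible and small whenever $f(\bn)\ne0$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:link}, $X^+$ is irreducible and has incompressible boundary. Let $f$ be given by Lemma~\ref{lem:generic}, and suppose that $f(\bn)\ne0$. Then $Z_\bn$ is irreducible. If it has a closed essential surface, isotope that surface into the interior of $X^+$ and take the action of Lemma~\ref{lem:trees}(1). Every component of $\partial X^+$ is elliptic.

In particular the longitudes of $\mathcal B_+$ are elliptic. Going down from $\partial W$ we meet $h(A_2),\dots,h(A_k)$ in this order. So~\eqref{eq:pushoff}, read from the top, and Lemma~\ref{lem:barrier} show that $h(S)\subset\partial W$ is elliptic. By Lemma~\ref{lem:curves}(2), $W$ is elliptic. The part of $Z_\bn$ above $\Sigma\times\{1/2\}$ is $W$ with a collar attached, so $\Sigma\times\{1/2\}$ is elliptic too.

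Since that part is a handlebody, $\pi_1(Z_\bn)$ is a quotient of the fundamental group of $(\Sigma\times[-1/2,1/2])\setminus N(K_0)$. Let $G$ be the group of the connected surface $(\Sigma\times\{0\})\setminus N(K_0)$. Take a loop in $\Sigma\times\{0\}$ that crosses $K_0$ once, and let $t_+$ and $t_-$ be the loops obtained by pushing it over and under $K_0$. Then $G$, $t_+$ and $t_-$ generate. The subgroups $\langle G,t_\pm\rangle$ are the groups of $\Sigma\times\{\pm1/2\}$, so they are elliptic. The element $t_+t_-^{-1}$ is a meridian of $K_0$, so it is elliptic, and by Lemma~\ref{lem:serre}(1) so is $\langle t_+,t_-\rangle$. Now Lemma~\ref{lem:serre}(2) shows that $\pi_1(Z_\bn)$ fixes a vertex, a contradiction.
\end{proof}

\begin{pro}
\label{pro:small}
For every $n_0$ there are $\bm,\bn\in\mathbb Z^d$, with all entries greater than $n_0$, such that $\kmn$ is small.
\end{pro}

\begin{proof}
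A nonzero polynomial cannot vanish on all integer vectors whose entries exceed a given bound. Choose $\bn$ with $f(\bn)\ne0$ and with entries greater than $n_0$. By Lemma~\ref{lem:filling} we can take the entries so large that filling $X_\ell$ along $\mathcal B_-\cup\mathcal B_+$ gives a hyperbolic manifold $X'$. Apply Lemma~\ref{lem:generic} to $X'$ and the tori around $\mathcal A$. Choose $\bm$, with entries greater than $n_0$, at which the resulting polynomial does not vanish.

Suppose that $E=E(\kmn)$ has a closed essential surface. Isotope it into the interior of $X'$ and take the action of $\pi_1(E)$ given by Lemma~\ref{lem:trees}(1). Then $\partial E$ and the longitudes of $\mathcal A$ are elliptic. By~\eqref{eq:pushoff} and Lemma~\ref{lem:barrier}, $S\subset\partial V$ is elliptic. By Lemma~\ref{lem:curves}(2), so is $V$.

The part of $E$ below $\Sigma\times\{-1/2\}$ is $V$ with a collar attached, and the part above is $Z_\bn$. Hence $\pi_1(Z_\bn)\to\pi_1(E)$ is onto, and both components of $\partial Z_\bn$ are elliptic. By Lemmas~\ref{lem:inner} and~\ref{lem:trees}(2), $\pi_1(Z_\bn)$ fixes a vertex. Then so does $\pi_1(E)$, a contradiction.
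\end{proof}

\section{Injectivity radius}
\label{sec:radius}

We now let $\ell$ vary. The aim of this section is:

\begin{pro}
\label{pro:radius}
As $\ell\to\infty$, $\vol(X_\ell)$ tends to infinity and $\vol\big((X_\ell)_{\le R}\big)$ stays bounded.
\end{pro}

Let $AH(\Sigma)$ be the space of conjugacy classes of discrete faithful representations of $\pi_1(\Sigma)$ into $\mathrm{PSL}_2(\mathbb C)$, with the algebraic topology. Let $\rho_\phi$ be the representation given by the fiber of the mapping torus of $\phi$. Its limit set is the whole sphere. Its quotient manifold is the infinite cyclic cover of the mapping torus, so it has infinite volume and injectivity radius greater than $R$ everywhere. We rely on four results about surface groups.
\begin{enumerate}
\item[(K1)] Translation length of weighted simple closed curves extends to a continuous function on $AH(\Sigma)\times\mathcal{ML}(\Sigma)$~\cite{brock}. A minimal filling lamination of length zero is not realizable, and is therefore an ending lamination~\cite{notes,bonahon,brock}.
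\item[(K2)] Let $\nu_i^\pm\to\nu^\pm$ in $\mathcal{ML}(\Sigma)$, where every nonzero measured lamination has positive intersection number with $\nu^+$ or $\nu^-$. If the lengths of $\nu_i^+$ and $\nu_i^-$ in $\rho_i\in AH(\Sigma)$ are bounded, then $\rho_i$ has a convergent subsequence~\cite[Theorem~6.3]{thurston2}.
\item[(K3)] An element of $AH(\Sigma)$ is determined by its end invariants~\cite{BCM}. In particular, one whose ending laminations are the two invariant laminations of $\phi$ is conjugate to $\rho_\phi$ by an isometry of $\HH$.
\item[(K4)] If discrete faithful representations converge algebraically to a topologically tame group whose limit set is the whole sphere, then their images also converge geometrically to that group~\cite[Theorem~9.2]{canary}.
\end{enumerate}

Represent $\phi$ by a PL homeomorphism that fixes a base point. Take either copy of $Q_\ell$ in $X_\ell$, and let $\widetilde Q_\ell\subset\HH$ be a component of its preimage in the universal cover. It is closed and convex, and its stabilizer is the image of a representation $\rho_\ell$ of $\pi_1(\Sigma)$. For $0\le j\le\ell$ put $\rho_{\ell,j}=\rho_\ell\circ\phi_*^j$.

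\begin{lem}
\label{lem:limit}
Suppose that $j_i\to\infty$ and $\ell_i-j_i\to\infty$, and write $\rho_i=\rho_{\ell_i,j_i}$. After passing to a subsequence and conjugating by isometries of $\HH$, the $\rho_i$ converge to $\rho_\phi$ algebraically and geometrically. Moreover, for $i$ large, any given compact set $\Omega\subset\HH$ lies in the interior of $\widetilde Q_{\ell_i}$ and projects into the complement of $(X_{\ell_i})_{\le R}$.
\end{lem}

\begin{proof}
Let $p$ be a curve of $h(P_k)$ and let $\delta$ be the dilatation of $\phi$. The weighted curves $\delta^{-j_i}\phi^{-j_i}(p)$ and $\delta^{j_i-\ell_i}\phi^{\ell_i-j_i}(c)$ converge to measured laminations $\nu^-$ and $\nu^+$ supported on the two invariant laminations of $\phi$. These curves are parabolic in $\rho_i$, so their lengths are zero. By (K2), a subsequence of $\rho_i$ converges. By (K1), $\nu^-$ and $\nu^+$ are ending laminations of the limit. By (K3) we may take the limit to be $\rho_\phi$, and by (K4) the convergence is also geometric.

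The attracting fixed points of the elements of $\rho_\phi(\pi_1(\Sigma))$ are dense in the sphere. So the closed $2R$-neighborhood of $\Omega$ lies in the interior of the convex hull of finitely many of them. These points are limits of attracting fixed points for $\rho_i$, and the convex hull of such points lies in $\widetilde Q_{\ell_i}$. Hence the neighborhood lies in the interior of $\widetilde Q_{\ell_i}$ for large $i$.

Suppose that for infinitely many $i$ some nontrivial $\gamma_i\in\pi_1(X_{\ell_i})$ moves a point of $\Omega$ a distance at most $2R$. Then $\gamma_i$ sends an interior point of $\widetilde Q_{\ell_i}$ to another, so it lies in the image of $\rho_i$. By geometric convergence, a subsequence of the $\gamma_i$ converges to a nontrivial element of the image of $\rho_\phi$. This element moves some point a distance at most $2R$, contrary to the choice of $\phi$.
\end{proof}

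\begin{proof}[Proof of Proposition~\ref{pro:radius}]
Given any sequence $\ell_i\to\infty$, apply Lemma~\ref{lem:limit} with $j_i=\lfloor\ell_i/2\rfloor$ and with $\Omega$ a ball. The volume of the image of $\Omega$ in $Q_{\ell_i}$ converges to the volume of its image in the quotient by $\rho_\phi$. The latter is as large as we like when $\Omega$ is large. Thus $\vol(X_\ell)\to\infty$.

To bound the thin part we cover $X_\ell$ by geodesic tetrahedra. Fix a triangulation $\mathcal T$ of $\Sigma$. Triangulate $B_0=\Sigma\times[0,1]$ so that the bottom carries $\mathcal T$ and the top carries $\phi(\mathcal T)$. Let $\Phi(y,t)=(\phi(y),t+1)$ and $B_j=\Phi^j(B_0)$. The blocks $B_0,\dots,B_{\ell-1}$ triangulate $\Sigma\times[0,\ell]$. Rescaling heights, identify this product with each of the two parts of $X_\ell$ where $1/4\le|t|\le3/4$, with the end $\ell$ facing $K_0$.

The two outer parts of $X_\ell$, which contain $V$ and $W$, do not depend on $\ell$. The middle part is the image under $\phi^\ell\times\mathrm{id}$ of $(\Sigma\times[-1/4,1/4])\setminus N(c)$. So the triangulation extends over $X_\ell$ using a number of further tetrahedra that does not depend on $\ell$.

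Identify $X_\ell$ with the complement of cusp neighborhoods of total volume less than $1$ in the hyperbolic manifold. We define an equivariant map $\sigma$ from its universal cover to $\HH$. Vertices outside the two products stay where they are. The vertices of each product are treated as follows. Fix a finite generating set of $\pi_1(\Sigma)$, and let $o_{\ell,j}\in\HH$ minimize the function
\begin{equation}
\label{eq:displacement}
y\mapsto\max_a\operatorname{dist}\big(y,\rho_{\ell,j}(a)y\big),
\end{equation}
where $a$ runs over the generators. This function is convex, and it is proper because the group is nonelementary. Let $\widetilde\Phi$ be the lift of $\Phi$ with $\widetilde\Phi\circ a=\phi_*(a)\circ\widetilde\Phi$ for $a\in\pi_1(\Sigma)$. Choose a lift $\tilde v$ of each vertex $v$ of $B_0$ that is not on the top, and set
\[\sigma\big(a\,\widetilde\Phi^j(\tilde v)\big)=\rho_\ell(a)\,o_{\ell,j}.\]
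Extend $\sigma$ equivariantly to all vertices, and then map each tetrahedron to the geodesic tetrahedron, possibly degenerate, spanned by the images of its vertices.

The geodesic homotopy from the inclusion to $\sigma$ is equivariant. Since horoballs are convex, it keeps the boundary inside the closed horoballs. So $\sigma$ descends to a map of degree one relative to the cusps, and its image contains everything outside the closed cusp neighborhoods.

We claim that there is a number $D$ such that the image of $B_j$ misses $(X_\ell)_{\le R}$ whenever $D\le j\le\ell-D$. If not, there are counterexamples $(\ell_i,j_i)$ as in Lemma~\ref{lem:limit}; pass to the subsequence given there. Then $\rho_{\ell_i,j_i}\to\rho_\phi$ and $\rho_{\ell_i,j_i+1}\to\rho_\phi\circ\phi_*$. The corresponding convex functions~\eqref{eq:displacement} converge locally uniformly to proper functions, so the points $o_{\ell_i,j_i}$ and $o_{\ell_i,j_i+1}$ stay bounded. Fix a lift of each tetrahedron of $B_0$ and apply $\widetilde\Phi^{j_i}$ to it. The map $\sigma$ sends the resulting vertices to points of the form
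\[\rho_{\ell_i,j_i}(a)\,o_{\ell_i,j_i}\qquad\text{or}\qquad\rho_{\ell_i,j_i}(a)\,o_{\ell_i,j_i+1},\]
with $a$ in a finite set independent of $i$. Thus all these geodesic tetrahedra lie in one closed ball $\Omega$. By Lemma~\ref{lem:limit} their projections eventually miss $(X_{\ell_i})_{\le R}$. This contradiction proves the claim.

It follows that $(X_\ell)_{\le R}$ is covered by the cusp neighborhoods and by a number of geodesic tetrahedra that is bounded independently of $\ell$. No geodesic tetrahedron has larger volume than the regular ideal one, so $\vol\big((X_\ell)_{\le R}\big)$ is bounded.
\end{proof}

\section{Hyperbolicity}
\label{sec:hyperbolicity}

The last step passes from the link to the knots.

\begin{pro}
\label{pro:hyperbolicity}
For each $\ell$ there is a number $n_0$ such that if all entries of $\bm$ and $\bn$ exceed $n_0$, then $K=\kmn$ is hyperbolic and
\[\vol(S^3\setminus K)\ge\vol(X_\ell)-1,\qquad
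\vol\big((S^3\setminus K)_{\le R}\big)\le\vol\big((X_\ell)_{\le R}\big)+1.\]
\end{pro}

\begin{proof}
By Lemmas~\ref{lem:sphere} and~\ref{lem:link}, $K$ is a knot in $S^3$ whose exterior is obtained by filling all cusps but one of the hyperbolic manifold $X_\ell$. The lengths of the slopes $1/m_i$ and $\pm1/n_i$ tend to infinity with $m_i$ and $n_i$. Now apply Lemma~\ref{lem:filling}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:knots}]
For each large $\ell$ take $n_0$ from Proposition~\ref{pro:hyperbolicity}, then take $\bm$ and $\bn$ from Proposition~\ref{pro:small}, and let $K^\ell=\kmn$. This knot is small and hyperbolic. Properties (2) and (3) follow from Propositions~\ref{pro:radius} and~\ref{pro:hyperbolicity}.
\end{proof}

\end{document}
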